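\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\add}{\mathrm{add}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\non}{\mathrm{non}}
\newcommand{\nul}{\mathcal{N}}
\newcommand{\meager}{\mathcal{M}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\baire}{\omega^\omega}
\newcommand{\reals}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Baumgartner's axiom and the additivity of measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{03E17, 03E35, 03E50}
\keywords{$\aleph_1$-dense sets, increasing sets, Cicho\'n's diagram, Y-c.c.}

\begin{abstract}
We prove that Baumgartner's axiom on $\aleph_1$-dense sets of reals implies $\add(\nul)>\aleph_1$, and so pushes all of Cicho\'n's diagram above $\aleph_1$. In the opposite direction, a weakening of Y-c.c.\ shows that the axiom can be forced without adding uncountable anticliques to open hypergraphs of finite dimension on a prescribed set of reals.
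\end{abstract}

\maketitle

\section{Introduction}

Baumgartner \cite{baumgartner} established the consistency of the following statement.

\begin{definition}
A set of reals is \emph{$\aleph_1$-dense} if it meets every nonempty open interval in exactly $\aleph_1$ points. \emph{Baumgartner's axiom}, BA, asserts that any two $\aleph_1$-dense sets of reals are order isomorphic.
\end{definition}

\noindent In its usual models BA is accompanied by Martin's Axiom, and it is a long-standing problem to determine which consequences of Martin's Axiom follow from BA alone. Abraham, Rubin and Shelah \cite{ars} derived $2^{\aleph_0}=2^{\aleph_1}$, and Todorcevic \cite{todorcevic:partitions} derived $\mathfrak b>\aleph_1$. The latter result takes care of five of the ten cardinals in Cicho\'n's diagram. To our knowledge, none of the other five, namely $\add(\nul)$, $\cov(\nul)$, $\add(\meager)$, $\cov(\meager)$ and $\non(\nul)$, was known to be large under BA. Switzer \cite{switzer} showed that certain Lipschitz variants of BA make the whole diagram large, and noted that the corresponding problem for linear orders is open. We solve it.

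\begin{theorem}
\label{maintheorem}
BA implies $\add(\nul)>\aleph_1$. Consequently, it implies that all cardinals in Cicho\'n's diagram are greater than $\aleph_1$.
\end{theorem}

\noindent The obstruction to BA that we produce is the one which Avraham and Shelah \cite{as} forced to coexist with Martin's Axiom.

\begin{definition}
An uncountable set $A\subset\reals$ is \emph{increasing} if for every $k\geq 1$, every uncountable family of pairwise disjoint injective $k$-tuples from $A$ contains tuples $u,v$ such that $u(i)<v(i)$ for all $i<k$.
\end{definition}

\noindent We construct an increasing set from $\add(\nul)=\aleph_1$ (Theorem~\ref{increasingtheorem}). It follows that $\add(\nul)>\aleph_1$ is also a consequence of the existence of a five element basis for uncountable linear orders (Corollary~\ref{basiscorollary}), and that BA refutes the Borel conjecture and cannot be forced over a model of CH without adding random reals (Corollary~\ref{borelcorollary}).

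Our starting point is the work of Chodounsk\'y and Zapletal \cite{cz} on Y-c.c. Define the \emph{trace} of a condition $q\in P$ on a countable elementary submodel $M$ as the set of elements of $RO(P)\cap M$ weaker than $q$. A poset is Y-c.c.\ if every such trace is contained in a filter which belongs to $M$. Capturing traces in this way prevents the poset from adding uncountable anticliques to open subsets of $X^\omega$, and in \cite{cz} the preservation of covers by null sets is obtained as a special case. We determine how much of this mechanism is compatible with BA. For a poset adding an isomorphism and a fixed number $m$, the relevant part of a trace can still be captured by an $m$-linked set (Theorem~\ref{posettheorem}). As a result, BA can be forced while all anticlique problems of finite dimension on a given set are preserved (Theorem~\ref{iterationtheorem}). However, the $m$-linked set depends on $m$, because a point may carry copies of the digits of earlier points, and these then dictate its position in the order. Our increasing set is built so that every point does this. A single decreasing function then yields a slalom, which is an anticlique of infinite dimension. Thus the boundary lies exactly between finite and infinite dimension (Corollary~\ref{dimensioncorollary}).

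Several ingredients come from earlier work. We rely on Bartoszy\'nski's characterization of $\add(\nul)$. The easy case $\mathfrak b=\aleph_1$ of Theorem~\ref{increasingtheorem} uses Todorcevic's method of unbounded families \cite{todorcevic:partitions}. The poset of Section~\ref{tracesection} is a version of Baumgartner's, and the technique of splitting a condition along a chain of models comes from \cite{as,ars}. The sets $B(\dot A,F)$ and their use are taken from \cite{cz}. The new contributions are the main case of Theorem~\ref{increasingtheorem} and the $m$-linked form of trace capturing. For recent work on BA and open coloring axioms see \cite{notaro}. Todorcevic's question whether BA implies $\mathfrak p>\aleph_1$ concerns a cardinal outside the diagram and is not addressed here.

Our notation is standard. In forcing, $q\leq p$ means that $q$ is stronger, $RO(P)$ is the Boolean completion of $P$, and $\|\phi\|$ is a Boolean value. A set of conditions is \emph{$m$-linked} if any $m$ of its elements have a common nonzero lower bound. For $m\leq\omega$ and $H\subset X^m$, an \emph{$H$-anticlique} is a set $Y\subset X$ with $Y^m\cap H=\emptyset$. A \emph{slalom of width $w$} is a function $S$ on $\omega$ such that $|S(n)|\leq w(n)$ for all $n$. It \emph{localizes} a function $f$ if $f(n)\in S(n)$ for all but finitely many $n$. By Bartoszy\'nski's theorem \cite{bartoszynski} (see \cite[Section 5]{blass}), $\add(\nul)$ is the least size of a family $F\subset\baire$ such that no single slalom of width $n\mapsto n$ localizes all members of $F$. We write $\sigma\sqsubseteq\tau$ if $\sigma$ is an initial segment of $\tau$, and $s(i)$ for the $i$-th element of a finite set $s$ of ordinals, counting from $0$.

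\section{Increasing sets: construction}

This section proves the central result of the paper.

\begin{theorem}
\label{increasingtheorem}
If $\add(\nul)=\aleph_1$, then there is an increasing set.
\end{theorem}

\begin{proof}
The lexicographic product of an $\omega$-sequence of countable linear orders embeds into $\reals$, by a scheme of nested closed intervals. It is therefore enough to find distinct points $a_\alpha$ for $\alpha<\omega_1$ in such a product with the following property.

\begin{itemize}
\item[($*$)] For every $k\geq 1$ and every uncountable family $\mathcal A$ of pairwise disjoint $k$-element subsets of $\omega_1$, there are $s,s'\in\mathcal A$ such that $a_{s(i)}<a_{s'(i)}$ for all $i<k$.
\end{itemize}

\noindent Indeed, any uncountable family of injective $k$-tuples can be thinned out so that one permutation arranges all of its members in the order of their indices. Note that in ($*$) the set $\{s(0)\colon s\in\mathcal A\}$ is unbounded in $\omega_1$.

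\begin{claim}
If $\mathfrak b=\aleph_1$, then there is a sequence in $\baire$ satisfying $(*)$.
\end{claim}

\begin{proof}
Let $\langle a_\alpha\colon\alpha<\omega_1\rangle$ be unbounded and strictly increasing in the order of eventual domination, and let $\mathcal A$ be as in ($*$). Thin out $\mathcal A$ and find $n_0$ so that $a_{s(0)}(n)\leq a_{s(i)}(n)$ for all $s\in\mathcal A$, $i<k$ and $n\geq n_0$. The family $\{a_{s(0)}\colon s\in\mathcal A\}$ is unbounded, so there are $n\geq n_0$ and $s_j\in\mathcal A$ for $j<\omega$ such that $a_{s_j(0)}(n)$ tends to infinity with $j$.

Pass to a subsequence so that for all $i<k$ and $l\leq n$, the sequence $\langle a_{s_j(i)}(l)\colon j<\omega\rangle$ is constant or strictly increasing. For $l=n$ it is strictly increasing, whatever $i$ is. Hence $a_{s_0(i)}$ lexicographically precedes $a_{s_1(i)}$ for every $i<k$.
\end{proof}

From now on assume that $\mathfrak b>\aleph_1$. Given nonempty finite sets $\Sigma_t$ for $t<\omega$, let $L_t$ be the set of all sequences of elements of $\Sigma_t$ of length at most $t$. We refer to the elements of $L_t$ as \emph{lists}. Put
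\[
N_t=\prod_{r<t}|L_r|\qquad\text{and}\qquad w(t)=t\cdot N_t^{\,t}.
\]
The number $w(t)$ depends only on the sets $\Sigma_r$ for $r<t$.

\begin{claim}
\label{recodingclaim}
There are nonempty finite sets $\Sigma_t$ and functions $g_\alpha\in\prod_t\Sigma_t$ for $\alpha<\omega_1$ such that no slalom of the associated width $w$ localizes all $g_\alpha$.
\end{claim}

\begin{proof}
Let $\{f_\alpha\colon\alpha<\omega_1\}\subset\baire$ be a family which is not localized by any slalom of width $n\mapsto n$. Since $\mathfrak b>\aleph_1$, after changing each $f_\alpha$ in finitely many places we may assume that there is $h\in\baire$ with $f_\alpha(n)<h(n)$ for all $\alpha$ and $n$.

We choose numbers $0=m_0<m_1<\dots$ by recursion. Write $I_j=[m_j,m_{j+1})$. For $e<2$ let $\Sigma^e_t=\prod_{n\in I_{2t+e}}h(n)$, and let $w^e$ be the width associated with the sets $\Sigma^e_t$. If $j=2t+e$, then $w^e(t)$ is determined by the numbers $m_i$ for $i<j$. Thus we can arrange that
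\[
w^e(t)\leq m_{2t+e}\quad\text{for all }t<\omega\text{ and }e<2.
\]

Let $g^e_\alpha(t)=f_\alpha\restriction I_{2t+e}$. Suppose that for each $e<2$ some slalom $S^e$ of width $w^e$ localizes all $g^e_\alpha$. We may assume that $S^e(t)\subset\Sigma^e_t$. For $n\in I_{2t+e}$ put $S(n)=\{\sigma(n)\colon\sigma\in S^e(t)\}$. Then $|S(n)|\leq m_{2t+e}\leq n$, and $S$ localizes all $f_\alpha$. This is impossible, so one of the two values of $e$ is as required.
\end{proof}

Fix such sets $\Sigma_t$ and functions $g_\alpha$. The next step makes each point carry the digits of all earlier points, with the earlier ones in front.

\begin{claim}
\label{chainclaim}
There are $a_\beta\in\prod_tL_t$ for $\beta<\omega_1$ such that

\begin{enumerate}
\item if $\alpha<\beta$, then $a_\alpha(t)$ is a proper initial segment of $a_\beta(t)$ for all but finitely many $t$;
\item $g_\beta(t)$ is the last entry of $a_\beta(t)$ for all but finitely many $t$;
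\item $t-|a_\beta(t)|$ tends to infinity with $t$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $a_0(0)$ be empty, and let $a_0(t)=\langle g_0(t)\rangle$ for $t>0$. Suppose that $\beta>0$ and the earlier points have been constructed. Choose a nondecreasing sequence $\langle\beta_j\colon j<\omega\rangle$ of ordinals below $\beta$ such that every $\alpha<\beta$ is at most some $\beta_j$. By (1) and (3) there are $t_0<t_1<\dots$ such that for all $t\geq t_j$,
\[
a_{\beta_0}(t)\sqsubseteq\dots\sqsubseteq a_{\beta_j}(t)\qquad\text{and}\qquad |a_{\beta_j}(t)|\leq t-j-1.
\]
For $t_j\leq t<t_{j+1}$ let $a_\beta(t)=a_{\beta_j}(t)^\smallfrown\langle g_\beta(t)\rangle$, and for $t<t_0$ let $a_\beta(t)$ be empty. Items (2) and (3) are immediate. For (1), choose $i$ with $\alpha\leq\beta_i$. For all sufficiently large $t$, the list $a_\alpha(t)$ is an initial segment of $a_{\beta_i}(t)$, which is a proper initial segment of $a_\beta(t)$.
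\end{proof}

Order each $\Sigma_t$ linearly in any way. Order $L_t$ lexicographically, with every list preceding its proper extensions, and order $\prod_tL_t$ lexicographically. The points $a_\beta$ are distinct by Claim~\ref{chainclaim}(1). We will show that they satisfy ($*$).

Suppose that $k$ and $\mathcal A$ form a counterexample. Thin out $\mathcal A$ and find $t^*\geq k$ so that
\begin{equation}
\label{coherence}
a_{s(0)}(t)\sqsubseteq a_{s(i)}(t)\quad\text{for all }s\in\mathcal A,\ i<k,\text{ and }t\geq t^*.
\end{equation}
The \emph{past} of $s\in\mathcal A$ at $t$ is the tuple $\langle a_{s(i)}\restriction t\colon i<k\rangle$. There are at most $N_t^k$ possible pasts at $t$.

\begin{claim}
\label{pastclaim}
If $t\geq t^*$ and $s,s'\in\mathcal A$ have the same past at $t$, then one of the lists $a_{s(0)}(t)$, $a_{s'(0)}(t)$ is an initial segment of the other.
\end{claim}

\begin{proof}
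Otherwise there is a first position at which both lists have an entry and the entries differ. Say that the entry of $a_{s(0)}(t)$ is the smaller one. By (\ref{coherence}), for every $i<k$ the lists $a_{s(i)}(t)$ and $a_{s'(i)}(t)$ first differ at the same position, with the same two entries. Since $a_{s(i)}\restriction t=a_{s'(i)}\restriction t$, it follows that $a_{s(i)}<a_{s'(i)}$ for all $i<k$. This contradicts the choice of $\mathcal A$.
\end{proof}

For $t\geq t^*$, let $S(t)$ be the set of all entries of the lists $a_{s(0)}(t)$ for $s\in\mathcal A$. For $t<t^*$, let $S(t)=\emptyset$. By Claim~\ref{pastclaim}, the members of $\mathcal A$ with a given past contribute only entries of a single list, so at most $t$ entries. Therefore $|S(t)|\leq t\cdot N_t^k\leq w(t)$ for $t\geq t^*$.

Given $\alpha<\omega_1$, choose $s\in\mathcal A$ with $s(0)>\alpha$. By items (1) and (2) of Claim~\ref{chainclaim}, $g_\alpha(t)$ is an entry of $a_{s(0)}(t)$ for all but finitely many $t$. Thus $S$ is a slalom of width $w$ which localizes every $g_\alpha$, contradicting Claim~\ref{recodingclaim}.
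\end{proof}

\section{Increasing sets: consequences}

Only increasing sets in dimension two are needed for the applications.

\begin{corollary}
\label{farcorollary}
If $\add(\nul)=\aleph_1$, then there is an uncountable set $A\subset\reals$ such that no uncountable subset of $A$ is order isomorphic to a subset of $-A$.
\end{corollary}

\begin{proof}
Let $A$ be increasing. An isomorphism as in the statement gives an uncountable, strictly decreasing partial function $f$ from $A$ to $A$. It has at most one fixed point, and each real occurs in at most two of the pairs $\langle x,f(x)\rangle$. Hence there are uncountably many such pairs which are injective and pairwise disjoint. As $A$ is increasing, two of them satisfy $x<y$ and $f(x)<f(y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
Every uncountable set $A\subset\reals$ has a subset isomorphic to some $\aleph_1$-dense set $D$. Under BA, the sets $D$ and $-D$ are isomorphic, so the conclusion of Corollary~\ref{farcorollary} fails. Therefore $\add(\nul)>\aleph_1$. Finally, $\add(\nul)$ is the least cardinal in Cicho\'n's diagram \cite{bj}.
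\end{proof}

A \emph{basis} for the uncountable linear orders is a family of uncountable linear orders such that every uncountable linear order contains a copy of one of them. Moore \cite{moore} proved that PFA yields a basis with five elements.

\begin{corollary}
\label{basiscorollary}
If the uncountable linear orders have a five element basis, then $\add(\nul)>\aleph_1$.
\end{corollary}

\begin{proof}
Let $C$ be a Countryman line. It is well known that such lines exist in ZFC, and that no two of $\reals$, $\omega_1$, $\omega_1^*$, $C$, $C^*$ have isomorphic uncountable suborders; see \cite{moore}. If $A$ is as in Corollary~\ref{farcorollary}, then the same is true of the six orders $A$, $-A$, $\omega_1$, $\omega_1^*$, $C$, $C^*$. Every basis then has at least six elements.
\end{proof}

\begin{corollary}
\label{borelcorollary}
Under BA, every set of reals of size $\aleph_1$ has strong measure zero. Every model of BA extending a model $V$ of CH contains Cohen reals and random reals over $V$.
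\end{corollary}

\begin{proof}
Sets of size less than $\cov(\meager)$ have strong measure zero \cite{bj}. In the extension there are at most $\aleph_1$ Borel codes from $V$, while $\cov(\meager)$ and $\cov(\nul)$ exceed $\aleph_1$.
\end{proof}

The converse of Theorem~\ref{increasingtheorem} fails, since increasing sets are consistent with $\mathrm{MA}_{\aleph_1}$ \cite{as}. Our construction makes all coordinates of two tuples move in the same direction, and we do not know whether other patterns can be obtained.

\begin{question}
Does $\add(\nul)=\aleph_1$ imply that there is an uncountable injective partial function on $\reals$ with no uncountable monotone subfunction?
\end{question}

\section{Linked traces}
\label{tracesection}

We now turn to the limits of Theorem~\ref{maintheorem}. Fix a set $X\subset\baire$ of size $\aleph_1$. If $P$ is a poset, $\dot A$ is a $P$-name for a subset of $X$, and $F\subset RO(P)$, then following \cite{cz} we write
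\[
B(\dot A,F)=\{x\in X\colon \|\dot A\cap O\neq\emptyset\|\in F\text{ for every open }O\ni x\}.
\]
The proof of \cite[Theorem 2.3]{cz} shows that in a Y-c.c.\ extension, $\dot A$ is covered by countably many sets $B(\dot A,F)$ with $F$ a filter. We weaken both the covering and the demand on $F$.

\begin{definition}
Let $2\leq m<\omega$. A poset $P$ has \emph{$m$-linked traces on $X$} if, for every name $\dot A$ for a subset of $X$ which some condition forces to be uncountable, there is an $m$-linked set $F\subset RO(P)$ such that $B(\dot A,F)$ is uncountable.
\end{definition}

\begin{theorem}
\label{preservationtheorem}
Suppose that $P$ has $m$-linked traces on $X$, and that $H\subset X^m$ is open and has no uncountable anticlique. Then $H$ has no uncountable anticlique in the $P$-extension.
\end{theorem}

\begin{proof}
Suppose that $p$ forces $\dot A$ to be an uncountable anticlique. We may assume that $\dot A$ is forced to be empty if $p$ is not in the generic filter. Let $F$ be $m$-linked with $B(\dot A,F)$ uncountable. Then $B(\dot A,F)$ is not an anticlique, so there are open sets $O_i$ for $i<m$, each meeting $B(\dot A,F)$, such that $\prod_i(O_i\cap X)\subset H$. The values $\|\dot A\cap O_i\neq\emptyset\|$ belong to $F$. Their meet is nonzero and forces that $\dot A$ is not an anticlique, a contradiction.
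\end{proof}

\begin{theorem}
\label{posettheorem}
Assume CH, and let $D_0,D_1$ be $\aleph_1$-dense sets of reals. There is a c.c.c.\ poset of size $\aleph_1$ which adds an isomorphism from $D_0$ onto $D_1$ and has $m$-linked traces on $X$ for every $m\geq 2$.
\end{theorem}

\begin{proof}
Let $\langle M_\alpha\colon\alpha<\omega_1\rangle$ be a continuous $\in$-chain of countable elementary submodels of a large $H_\theta$, with $X,D_0,D_1\in M_0$. By CH, every object coded by a real belongs to some $M_\alpha$. For a point $r$ of $\reals$ or $\baire$, let $\hgt(r)$ be the least $\alpha$ such that $r\in M_{\alpha+1}$. If $\hgt(r)>0$, then $r\notin M_{\hgt(r)}$. A \emph{block} is an interval $[\lambda,\lambda+\omega)$, where $\lambda$ is zero or a countable limit ordinal.

Let $P$ consist of the finite, strictly increasing partial functions $p$ from $D_0$ to $D_1$ such that

\begin{itemize}
\item for $\langle a,b\rangle\in p$, the ordinals $\hgt(a)$ and $\hgt(b)$ are distinct and lie in the same block;
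\item the map $\langle a,b\rangle\mapsto\max\{\hgt(a),\hgt(b)\}$ is injective on $p$.
\end{itemize}

\noindent The ordering is reverse inclusion. The member of a pair with the greater height is its \emph{upper} member, and the other one is its \emph{lower} member.

By elementarity, for every $\beta$ the points of $D_0$ of height $\beta$ are dense in $\reals$, and likewise for $D_1$. Hence any point of $D_0$ or $D_1$ can be added to the domain or range of any condition, by choosing its partner at a greater, unused height in the same block. Thus $P$ adds an isomorphism. The remaining properties follow from one claim.

\begin{claim}
\label{traceclaim}
Suppose that $m\geq 2$, $E\subset X$ is uncountable, and $p_x\in P$ for $x\in E$. There is an uncountable set $Z\subset X$ such that, whenever open sets $O_i$ for $i<m$ all meet $Z$, there are points $x_i\in E\cap O_i$ for which $\bigcup_{i<m}p_{x_i}\in P$.
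\end{claim}

\begin{proof}
Only countably many pairs lie in any one block. Apply the $\Delta$-system lemma to the sets of blocks used by the conditions, and thin out $E$ to get the following.

\begin{itemize}
\item $p_x=r\cup q_x$, where $r$ is fixed, and no block is used by two of the sets $r$ and $q_x$ for $x\in E$.
\item $q_x=\{\langle a^j_x,b^j_x\rangle\colon j<n\}$ for a fixed $n$.
\item There are open rational rectangles $R^j$ with $\langle a^j_x,b^j_x\rangle\in R^j$ for all $x\in E$, such that adding one point of each $R^j$ to $r$ always gives a strictly increasing function with $|r|+n$ elements.
\end{itemize}

\noindent If $n=0$, then $Z=E$ works, so assume $n>0$. For $x_0,\dots,x_{m-1}\in E$, the union of the conditions $p_{x_i}$ is a condition provided that
\begin{equation}
\label{amalgam}
\begin{gathered}
\text{for each }j<n,\text{ the pairs }\langle a^j_{x_i},b^j_{x_i}\rangle\text{ for }i<m\text{ are distinct}\\
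\text{and form a strictly increasing function.}
\end{gathered}
\end{equation}

Let $u_x=\langle x,a^0_x,b^0_x,\dots,a^{n-1}_x,b^{n-1}_x\rangle\in\baire\times\reals^{2n}$. We call the last $2n$ coordinates \emph{real coordinates}. Let $K$ be the closure of $\{u_x\colon x\in E\}$, and choose $\gamma>0$ with $K\in M_\gamma$. Fix $y\in E$ such that all coordinates of $u=u_y$ have height at least $\gamma$. Let $\alpha_0<\dots<\alpha_{d-1}$ be the heights that occur.

Divide the coordinates into $d$ groups according to their heights in $u$, and write $u=\langle u^0,\dots,u^{d-1}\rangle$. Regard $K$ as a set of $d$-tuples in the same way, and let $e$ be the group containing the coordinate $y$. For every $l<d$, the tuple $u\restriction l=\langle u^0,\dots,u^{l-1}\rangle$ belongs to $M_{\alpha_l}$, while no coordinate of $u^l$ does.

Call a set $W$ of tuples in the space of group $l$ \emph{wide} if, for every finite set $c\subset\reals$, some element of $W$ has no real coordinate in $c$. By elementarity, every such set $W\in M_{\alpha_l}$ which contains $u^l$ is wide. From $m$ wide sets one can successively choose one element each, so that the chosen elements are pairwise distinct in every real coordinate.

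By downward recursion on $l<d$ we choose basic open boxes $U^l_i$ for $i<m$ in the space of group $l$. In each real coordinate of the group, these $m$ boxes will project to pairwise disjoint rational intervals. Along the way we put $K_d=K$ and
\[
K_l=\{v\colon\text{for every }i<m\text{ there is }z\in U^l_i\text{ with }v^\smallfrown\langle z\rangle\in K_{l+1}\}.
\]
Each $K_l$ is definable from $K$ and finitely many basic open sets, so it belongs to $M_\gamma$. We will maintain $u\restriction l\in K_l$. Given $K_{l+1}$, let
\[
W_l=\{z\colon (u\restriction l)^\smallfrown\langle z\rangle\in K_{l+1}\}.
\]
This set belongs to $M_{\alpha_l}$ and contains $u^l$, so it is wide. If $l\neq e$, choose $m$ elements of $W_l$ which are pairwise distinct in every real coordinate, and let the boxes $U^l_i$ be sufficiently small neighborhoods of them. Then $u\restriction l\in K_l$.

When the recursion reaches $e$, we define $Z$. For an open set $O\subset\baire$, let $W_e(O)$ be the set of elements of $W_e$ whose $\baire$-coordinate lies in $O$. Let
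\[
Z=\{x\in X\colon W_e(O)\text{ is wide for every basic open }O\ni x\}.
\]
Then $Z\in M_{\alpha_e}$. If $O$ is a basic neighborhood of $y$, then $u^e\in W_e(O)\in M_{\alpha_e}$, and so $y\in Z$. Since $y\notin M_{\alpha_e}$, the set $Z$ is uncountable.

Now let $O_i$ for $i<m$ be open sets meeting $Z$. The sets $W_e(O_i)$ are wide. Choose one element of each, pairwise distinct in every real coordinate. Let $U^e_i$ be sufficiently small neighborhoods of these elements, with the $\baire$-projection of $U^e_i$ contained in $O_i$. Then $u\restriction e\in K_e$, and the recursion continues down to $0$ as described above.

In the end, $K_0$ contains the empty sequence. Unraveling the definitions, for every function $\sigma\colon d\to m$ the open set $\prod_{l<d}U^l_{\sigma(l)}$ meets $K$. It therefore contains $u_{x(\sigma)}$ for some $x(\sigma)\in E$.

It remains to select $m$ functions $\sigma$. A real coordinate $c$ in group $l$ and a permutation $\pi$ of $m$ determine a linear order $<_{c,\pi}$ on $m$: put $i<_{c,\pi}i'$ if the $c$-projection of $U^l_{\pi(i)}$ lies to the left of that of $U^l_{\pi(i')}$. As $\pi$ varies, every linear order on $m$ is obtained. Since $p_y$ is a condition, each group contains the upper member of at most one pair of $q_y$, and the lower member of that pair lies in an earlier group.

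Choose permutations $\pi_l$ by upward recursion on $l<d$. If group $l$ contains the upper member $c$ of a pair whose lower member $c'$ is in group $l'$, choose $\pi_l$ so that $<_{c,\pi_l}$ equals $<_{c',\pi_{l'}}$. Otherwise let $\pi_l$ be the identity. Put $\sigma_i(l)=\pi_l(i)$ and $x_i=x(\sigma_i)$. These points satisfy (\ref{amalgam}), and $x_i\in O_{\pi_e(i)}$. After reindexing, they are as required.
\end{proof}

To verify the c.c.c., index any $\aleph_1$ conditions by $X$, and apply the claim with $m=2$ to two disjoint open sets meeting $Z$.

Finally, let $m\geq2$ and let $\dot A$ be a name for a subset of $X$ which some condition forces to be uncountable. The set $E$ of those $x\in X$ for which some condition $p_x$ forces $x\in\dot A$ is uncountable. Let $Z$ be given by the claim, and let
\[
F=\{\|\dot A\cap O\neq\emptyset\|\colon O\text{ is open and meets }Z\}.
\]
The claim shows that $F$ is $m$-linked, and clearly $Z\subset B(\dot A,F)$.
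\end{proof}

The set $Z$ plays the part of the filter in the definition of Y-c.c. It belongs to the model just below $y$, and it captures the values $\|\dot A\cap O\neq\emptyset\|$ for $O\ni y$, all of which are weaker than $p_y$. It depends on $m$ through the boxes chosen in the groups above $e$. Corollary~\ref{dimensioncorollary} will show that this restriction to one finite dimension at a time is unavoidable.

\section{An iteration theorem}

As in \cite{cz}, $\mathrm{YMA}_{\aleph_1}$ denotes Martin's Axiom for Y-c.c.\ posets and $\aleph_1$ many dense sets.

\begin{theorem}
\label{iterationtheorem}
Assume GCH, and let $X\subset\baire$ be uncountable. There is a c.c.c.\ extension satisfying BA, $\mathrm{YMA}_{\aleph_1}$ and $\mathfrak c=\aleph_2$ with the following property. If $2\leq m<\omega$ and $H\subset X^m$ is a ground model open set with no uncountable anticlique in the ground model, then $H$ has no uncountable anticlique in the extension.
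\end{theorem}

\begin{proof}
Let $\mathcal H$ be the family of all such sets $H$. In any c.c.c.\ extension, call a poset $Q$ \emph{harmless} if it is c.c.c.\ and the following holds. Whenever $H\in\mathcal H$ has dimension $m$, $E\subset X$ is uncountable, and $q_x\in Q$ for $x\in E$, there is a tuple $\langle x_i\colon i<m\rangle\in H\cap E^m$ such that the conditions $q_{x_i}$ have a common lower bound. This property is downward absolute between models with the same $\omega_1$.

\begin{claim}
\label{harmlessclaim}
A c.c.c.\ poset is harmless if and only if it forces that no member of $\mathcal H$ has an uncountable anticlique.
\end{claim}

\begin{proof}
If $q$ forces $\dot A$ to be an uncountable anticlique, choose conditions $q_x\leq q$ forcing $x\in\dot A$ for uncountably many $x$. They show that the poset is not harmless. Conversely, suppose that $H$ and $\langle q_x\colon x\in E\rangle$ show that the poset is not harmless. The set of those $x\in E$ for which $q_x$ is in the generic filter is then forced to be an $H$-anticlique. By the c.c.c., some condition forces it to be uncountable.
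\end{proof}

Build a finite support iteration of length $\omega_2$ of c.c.c.\ posets of size at most $\aleph_1$. CH holds at every intermediate stage. Use the standard bookkeeping, so that every pair of $\aleph_1$-dense sets and every partial order on a subset of $\omega_1$ in the final model is considered at cofinally many stages. For a pair of $\aleph_1$-dense sets, force with the poset of Theorem~\ref{posettheorem}. For a partial order, force with it if it is harmless, and do nothing otherwise. The final model satisfies BA and $\mathfrak c=\aleph_2$.

We show by induction on $\lambda\leq\omega_2$ that no $H\in\mathcal H$ has an uncountable anticlique in $V[G_\lambda]$. The successor step follows from Theorems~\ref{preservationtheorem} and~\ref{posettheorem} and Claim~\ref{harmlessclaim}. Let $\lambda$ be a limit, and suppose that $Y\in V[G_\lambda]$ is an uncountable $H$-anticlique.

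If $\lambda$ has countable cofinality, then by the finiteness of supports $Y$ is a countable union of sets from earlier models, and one of them is uncountable. If $\lambda$ has uncountable cofinality, consider the closure of $Y$ in $X$. It is an anticlique because $H$ is open. It is determined by the set of basic open sets which meet $Y$, so it belongs to an earlier model. Both cases contradict the induction hypothesis.

It remains to verify $\mathrm{YMA}_{\aleph_1}$. In the final model, let $P$ be Y-c.c.\ and let $\aleph_1$ many dense subsets of $P$ be given. By \cite[Theorem 2.1 and Corollary 2.5]{cz}, $P$ is c.c.c.\ and adds no uncountable anticlique to an open subset of $X^\omega$ which had none. Applying this to the sets $H\times X^\omega$ for $H\in\mathcal H$, we see that $P$ is harmless.

Choose a suborder $Q\subset P$ of size at most $\aleph_1$ such that the given dense sets have dense intersections with $Q$, and every finite subset of $Q$ with a lower bound in $P$ has one in $Q$. Then $Q$ is harmless. A copy of $Q$ on a subset of $\omega_1$, together with the dense sets, belongs to an intermediate model, and it is harmless in every later intermediate model. Hence it is used at a later stage. The resulting filter generates the required filter on $P$.
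\end{proof}

By Theorem~\ref{maintheorem}, under BA every uncountable subset of $\baire$ has an uncountable subset with at most $n+1$ values at each coordinate $n$. The first item below shows that this cannot be improved to bounded branching. The second shows that Theorem~\ref{iterationtheorem} fails for $m=\omega$, the dimension preserved by Y-c.c.

\begin{corollary}
\label{dimensioncorollary}
Assume GCH, and let $X\subset\baire$ be a Luzin set.

\begin{enumerate}
\item In some c.c.c.\ extension, BA and $\mathrm{YMA}_{\aleph_1}$ hold, and for every $k\geq 2$, no uncountable subset of $X$ consists of branches of a tree in which each node has at most $k$ immediate successors. In this extension, $\mathrm{MA}_{\aleph_1}$ for $\sigma$-$k$-linked posets fails for every $k\geq2$.
\item There is an open set $H\subset X^\omega$ with no uncountable anticlique which acquires one in every $\omega_1$-preserving extension satisfying BA.
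\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $H_k\subset X^{k+1}$ consist of the tuples whose members, for some $n$, agree below $n$ and take pairwise distinct values at $n$. This set is open, and its anticliques are exactly the subsets of $X$ contained in the set of branches of a tree as in the statement. They are nowhere dense in $\baire$, and hence countable. Apply Theorem~\ref{iterationtheorem}.

The poset of finite $H_k$-anticliques is $\sigma$-$k$-linked. To see this, classify a condition $p$ by a number $n$ such that the restrictions $x\restriction n$ for $x\in p$ are distinct, together with the set of these restrictions. The union of any $k$ conditions in one class is a condition. By the c.c.c., some condition forces the union of the generic filter to be uncountable. Therefore $\mathrm{MA}_{\aleph_1}$ for $\sigma$-$k$-linked posets would yield an uncountable $H_k$-anticlique.

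For (2), let $H$ consist of the sequences $\langle x_i\colon i<\omega\rangle\in X^\omega$ such that $|\{x_i(n)\colon i<\omega\}|>n+1$ for some $n$. This set is open, and its anticliques are again nowhere dense and hence countable. In an extension as in the statement, Theorem~\ref{maintheorem} gives a slalom $S$ of width $n\mapsto n$ which localizes all members of $X$. For some $n_0$, uncountably many $x\in X$ have the same restriction to $n_0$ and satisfy $x(n)\in S(n)$ for all $n\geq n_0$. They form an $H$-anticlique.
\end{proof}

\begin{question}
Does BA imply $\mathrm{MA}_{\aleph_1}$ for Borel posets which are $\sigma$-$k$-linked for every $k$?
\end{question}

\end{document}
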